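\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{theorem_A}{Polynomial Theorem (Thm.~\ref{thm:polynomial})}
\newtheorem*{theorem_B}{Rational Theorem (Thm.~\ref{thm:rational})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\SS{\mathcal S}
\def\RR{\mathcal R}
\def\C{\mathbb C}
\def\LL{\mathbb L}

\begin{document}

\title{Irreducibility of Preperiodic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge 3$, $k\ge 0$ and $n\ge 1$, the polynomials of degree $d$ with a marked
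critical point of preperiod $k$ and period $n$ form an irreducible hypersurface in moduli
space. So do the rational maps. For cubic polynomials this proves the conjecture, going back
to Milnor, that all the preperiodic curves are irreducible. The proof is a residue computation
in slices of parameter space of the kind modelled by the tautological lamination.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A critical point has {\em type $(k,n)$} if its orbit reaches a cycle after exactly $k$ steps,
and this cycle has length $n$. In the moduli space of degree $d$ polynomials with a marked
critical point, the maps whose marked point has type $(k,n)$ make up a hypersurface. We write
$\SS^d_{k,n}$ for its Zariski closure, and $\RR^d_{k,n}$ for the corresponding hypersurface in
the moduli space of rational maps.

Let the marked critical point vary while all the others escape quickly. The result is a slice
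of parameter space of the kind studied by Branner--Hubbard \cite{BH} and by Calegari
\cite{Calegari}, who counts its pieces by means of the {\em tautological lamination}. The
hypersurface $\SS^d_{k,n}$ meets such a slice in a finite set, of size exponential in $k+n$.
The most basic global question is whether all these points lie on one irreducible component.

Milnor \cite{Milnor} asked this for the curves $\SS^3_{0,n}$, and Arfeux--Kiwi \cite{AK} proved
that they do. The same is conjectured for every $\SS^3_{k,n}$. It was proved by arithmetic
methods for $n=1$ by Buff--Epstein--Koch \cite{BEK} and for $n=2$ by Patra \cite{Patra}. In
higher degree we know only of partial results, for $n=1$ and prime $d$ \cite{Patra_prime}.
Our first theorem answers the question for all types in all degrees $d\ge3$:

\begin{theorem_A}
$\SS^d_{k,n}$ is irreducible for all $d\ge 3$, $k\ge 0$ and $n\ge 1$.
\end{theorem_A}

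Our second theorem does the same for rational maps:

\begin{theorem_B}
$\RR^d_{k,n}$ is irreducible for all $d\ge 3$, $k\ge 0$ and $n\ge 1$.
\end{theorem_B}

The proofs do not use the earlier irreducibility results. They say nothing about quadratic
rational maps.

Here is the idea. Each component $C$ defines a linear functional $\tau_C$, a sum of residues
over the points where $C$ meets a slice. Different components give independent functionals.
The values of $\tau_C$ depend polynomially on the slice (\S~\ref{section:traces}), and we can
estimate them as the slice goes to infinity (\S~\ref{section:ends}). There is a spanning set
of test functions, indexed by words, such that on all but essentially one of them the values
decay, and therefore vanish (\S~\ref{section:words}). This leaves room for only one component.

\section{Critical orbits}

Fix $d\ge3$, $k$ and $n$, and put $J:=k+n-1$. A polynomial with a marked critical point is
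conjugate to
$$f(z)=z^2q(z)+v,\qquad q \text{ monic of degree } d-2,$$
with marked point $0$. This form is unique up to conjugation by $(d-1)$st roots of unity.
As coordinates we use $v$ and the lower coefficients of $q$. Define
$$x_j:=f^j(0),\qquad Q:=x_{k+n}-x_k,\qquad \Pi:=x_1x_2\cdots x_J .$$
The polynomial $Q$ is monic in $v$ of degree $d^J$. So every component of $\{Q=0\}$ is finite
and surjective over the space of $q$'s. The maps of type $(k,n)$ are the zeros of $Q$ for which
$x_0,\dots,x_J$ are distinct. Hence their closure $D$ is a union of components of $\{Q=0\}$,
and $\SS^d_{k,n}$ is the image of $D$. If $J=0$ then $D=\{v=0\}$; until
\S~\ref{section:rational} we assume $J\ge1$.

The set $D$ is not empty. For $k\ne1$ there is a map $z^2+c$ of type $(k,n)$, and by Hurwitz's
theorem there are nearby maps $\epsilon z^d+z^2+c'$ of the same type. For $k=1$, start with
$z^d+c$ of type $(0,n)$, take $q=z^{d-3}(z-\alpha)$ with $\alpha\neq 0$ small, and solve
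$x_n=\alpha$ for $v$ near $c$.

There are only two ways for the type to drop in a limit. The next lemma applies equally to
rational maps.

\begin{lemma}[Collisions]\label{lemma:collisions}
Suppose maps of type $(k,n)$ converge to $f_0$ of type $(k_0,n_0)\ne(k,n)$. Then $k\geq 1$, and
either
\begin{enumerate}
\item $k_0<k$, $n_0=n$, and $x_{k-1}$ and $x_J$ tend to the same critical point of $f_0$; or
\item $k_0=k$, $n=mn_0$ with $m>1$, and the multiplier $\zeta$ of the cycle of $f_0$ satisfies
$\zeta^m=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $k_0\le k$ and $n_0\mid n$. If $k_0<k$, the limits of $x_{k-1}$ and $x_J$ are periodic
points with the same image, so they are equal. As $x_{k-1}\ne x_J$ have the same image, the
limit is critical. If $n_0<n$, distinct fixed points of $f^n$ merge, so $\zeta^{n/n_0}=1$. In
this case the cycle contains no critical point, so $k_0=k\geq1$.
\end{proof}

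We shall need a function that vanishes at all these collisions.

\begin{definition}[Marking]\label{definition:marking}
Call the integers $1,\dots,J$ {\em positions}. If $k=0$, no position is marked. If $k\ge1$, let
$p_1<\dots<p_\omega$ be the primes dividing $n$, and {\em mark} the positions
$J-\omega,\dots,J$. Each marked position $j$ has a {\em partner} $j'$. We set $J':=k-1$, and for
$1\le i\le\omega$,
$$(J-i)':=\begin{cases} J & \text{if $n$ is prime,}\\ J-i-n/p_i & \text{if $n$ is composite.}\end{cases}$$
Let $h$ be the product of $x_j-x_{j'}$ over the marked positions.
\end{definition}

Since $i+n/p_i$ is non-increasing in $i$, for composite $n$ we have
\begin{equation}\label{eq:partners}
k+n/2-2\le (J-i)'\le J-\omega-2 .
\end{equation}
So if $k\ge1$, then $h$ has the factor $x_J-x_{k-1}$, and for each prime $p\mid n$ a factor
$x_j-x_{j'}$ with $j,j'\ge k$ and $j\equiv j'$ mod $n/p$. The product $h\Pi$ does not vanish on
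maps of type $(k,n)$.

\section{Traces}\label{section:traces}

Let $f$ be a zero of $Q$, and put $\lambda:=(f^n)'(x_k)$. For a function $g$ holomorphic near
the orbit, let $\Lambda(g)$ be the derivative of $f_\epsilon^{k+n}(0)-f_\epsilon^k(0)$ at
$\epsilon=0$, where $f_\epsilon=f+\epsilon g$. By the chain rule,
$$\Lambda(g)=\sum_{j=0}^J\mu_j\,g(x_j),\qquad
\mu_j=\begin{cases}(f^{J-j})'(x_{j+1}) & j\ge k,\\ (\lambda-1)(f^{k-1-j})'(x_{j+1}) & j<k.\end{cases}$$
In particular $\mu_J=1$. The differential $dQ$ is the restriction of $\Lambda$ to the
polynomials $g$ of degree less than $d$ with $g'(0)=0$. If $X(0)=0$, the perturbation
$g=X\circ f-f'X$ moves each $x_j$ with velocity $X(x_j)$. Therefore
\begin{equation}\label{eq:cocycle}
\Lambda(X\circ f)=\Lambda(f'X)\qquad\text{whenever } X(0)=0 .
\end{equation}

\begin{lemma}[Gradient]\label{lemma:gradient}
Let $f$ range over a compact subset of $\{Q=0\}$, and let $g$ range over polynomials with
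$g'(0)=0$ of bounded degree and with bounded coefficients. Then $\Lambda(g)=O(\|dQ\|)$.
\end{lemma}
\begin{proof}
Put $\phi(z):=\Lambda\bigl(1/(z-f)\bigr)=\sum_j\mu_j/(z-x_{j+1})$. Apply \eqref{eq:cocycle} to
$X_w(x):=1/(w-x)-1/w$ to get $\phi(w)=\Lambda(f'X_w+1/w)$. For generic $z$, partial fractions
give
$$\frac1{z-f(x)}=\sum_{f(w)=z}\frac1{f'(w)(w-x)},\qquad\text{and so}\qquad
\sum_{f(w)=z}\frac1{f'(w)w^2}=0$$
by differentiating at $x=0$. Combining these formulas,
$$\phi(z)=\sum_{f(w)=z}\frac{\phi(w)+\Lambda(r_w)}{f'(w)^2},\qquad
r_w(x):=\frac{f'(w)-f'(x)}{w-x}+\frac{f'(x)-1}{w}-\frac{f'(w)}{w^2}\,x .$$
Now $r_w$ is a polynomial of degree less than $d$ with $r_w'(0)=0$, and its coefficients are
$O(1/|w|)$ for bounded $w$. So $\Lambda(r_w)=O(\|dQ\|/|w|)$.

Choose $R$ so large that $|f(z)|>\max(R,2|z|)$ for $|z|\ge R/2$. Integrate over $|z|<R$ and
change variables:
$$\int_{|z|<R}|\phi|\le\int_{|w|<R/2}|\phi|+O(\|dQ\|).$$
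Thus the integral of $|\phi|$ over $R/2<|z|<R$ is $O(\|dQ\|)$. For a polynomial $X$ we have
$\Lambda(X\circ f)=\frac1{2\pi i}\oint X\phi\,dz$ along any circle in this annulus. So
$\Lambda(X\circ f)=O(\|dQ\|)$ when $X$ has bounded degree and coefficients.

Finally divide $g$ by $xf'(x)$, to write $g=r+f'X$ with $X(0)=0$ and $\deg r<d$. Then
$r'(0)=0$, and $\Lambda(g)=\Lambda(r)+\Lambda(X\circ f)$.
\end{proof}

\begin{lemma}[Local bound]\label{lemma:local}
On compact subsets of $D$ we have $h\Pi=O(\|dQ\|)$.
\end{lemma}
\begin{proof}
It is enough to prove the bound along each convergent sequence $f\to f_0$ of maps of type
$(k,n)$. The {\em cluster} is the set of those $x_j$, $0\le j\le J$, with the same limit as
$x_J$. Let $\chi(x)$ be the product of $(x-x_i)^2/(x_J-x_i)^2$ over the $x_i$, $0\le i\le J$,
outside the cluster. Then $\chi=1+o(1)$ on the cluster. If $x_0$ is not in the cluster,
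Lemma~\ref{lemma:gradient} applies to $\chi$ times any bounded polynomial. If $f_0$ has type
$(k,n)$ then $\Lambda(\chi)=1$ and we are done. Two cases remain, from
Lemma~\ref{lemma:collisions}.

{\em The preperiod drops.} Put $\delta:=x_J-x_{k-1}$, so that $h=O(\delta)$. Apart from $x_J$
and $x_{k-1}$, the cluster contains only points $x_j$ with $j<k-1$. Since $f(x_J)=f(x_{k-1})$ we
have $f'(x_{k-1})=O(\delta)$, and so $\mu_j=O(\delta)$ for $j<k-1$. If $x_0$ is not in the
cluster, it follows that
$$\Lambda\bigl((x-x_{k-1})\chi\bigr)=\delta(1+o(1)),$$
which suffices.

Suppose $x_0$ is in the cluster. If $k=1$ then $\Lambda(x^2\chi)=x_J^2$, while
$h\Pi=O(x_J^2)$. Let $k>1$. The cluster consists of the points $x_{in}$. The map $f^n$ fixes
$x_J$, and its derivative on $|z|\le2|x_J|$ is $o(1)$. So $x_{in}=x_J(1+o(1))$ for $i\ge1$.
Therefore
$$\Lambda\bigl(x^2(x-x_{k-1})\chi\bigr)=x_J^2\,\delta(1+o(1)).$$
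Since $\Pi$ has the factors $x_{k-1}$ and $x_J$, we have $h\Pi=O(x_J^2\delta)$, as required.

{\em The period drops.} The cluster consists of the points $z_i:=x_{J-in_0}$ for $0\le i<m$,
and $\mu_{J-in_0}\to\zeta^i$. With indices mod $m$, the map $f^{n_0}$ takes $z_{i+1}$ to $z_i$.
So if $\delta:=z_1-z_0$, then $z_{i+1}-z_i=(\zeta^{-i}+o(1))\delta$. These differences add up
to zero, so $\zeta\ne1$. Consequently
$$\Lambda\bigl((x-x_J)\chi\bigr)
=\delta\Bigl(\sum_{i=0}^{m-1}\zeta^i\,\frac{1-\zeta^{-i}}{1-\zeta^{-1}}+o(1)\Bigr)
=\delta\Bigl(\frac{-m}{1-\zeta^{-1}}+o(1)\Bigr).$$
Let $p$ be a prime dividing $m$. Then $n_0\mid n/p$, so the corresponding factor of $h$ is the
difference of the images of two points of the cluster under an iterate of $f$. Thus
$h=O(\delta)$.
\end{proof}

In particular $dQ\ne0$ on maps of type $(k,n)$. So each component of $D$ is a simple factor of
$Q$, and $\partial_vQ$ does not vanish identically on it.

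\begin{definition}[Trace]
Let $C$ be a union of irreducible components of $D$, and let $g$ be a polynomial in $(q,v)$.
Define the rational function of $q$
$$\tau_C(g):=\sum_{v\,:\,(q,v)\in C}\frac{g\,\Pi}{\partial_vQ}.$$
\end{definition}

\begin{proposition}[No poles]\label{prop:no_poles}
If $h$ divides $g$, then $\tau_C(g)$ is a polynomial in $q$.
\end{proposition}
\begin{proof}
Where $\partial_vQ\neq0$, the hypersurface $C$ is locally a graph over the space of $q$'s, with
Euclidean volume element $\|dQ\|^2/|\partial_vQ|^2$ times that of the base. So the integral of
$|\tau_C(g)|^2$ over a compact set $K$ is at most a constant times the integral of
$|g\Pi|^2/\|dQ\|^2$ over the part of $C$ above $K$. This part is compact and has finite volume,
and the integrand is bounded by Lemma~\ref{lemma:local}. A locally square integrable rational
function has no poles.
\end{proof}

\begin{remark}
The contraction in Lemma~\ref{lemma:gradient} is Thurston's. Its use to prove transversality is
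due to Tsujii, Levin and Epstein; see \cite{Tsujii,Levin,BE}. For $\SS^3_{0,n}$, the form
$dq/\partial_vQ$ and its behavior at infinity are the basis of the computation of the Euler
characteristic by Bonifant--Kiwi--Milnor \cite{BKM}.
\end{remark}

\section{Ends}\label{section:ends}

Choose distinct nonzero numbers $\alpha_1,\dots,\alpha_{d-2}$ such that every point of $D$ over
$\prod_i(z-\alpha_i)$ has type $(k,n)$ and $\partial_vQ\ne0$. A generic choice will do. In this
section and the next,
$$q(z)=\prod_i(z-t\alpha_i).$$
When $d=3$ we rescale $t$ so that $q(z)=z-t$.

Following Kiwi \cite{Kiwi}, we work over the field $\LL$ of Puiseux series in $1/t$. It is
algebraically closed, with residue field $\C$ and a non-archimedean absolute value for which
$|t|>1$. Put $T:=|t|^{d-2}$. The symbol $o$ now denotes any element with $|o|<1$.

An {\em end} is a value $v\in\LL$ with $(q,v)\in D$. Each end has type $(k,n)$ and lies on
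exactly one component of $D$. The trace $\tau_C(g)$ is a sum over the ends on $C$, and extends
$\C(t)$-linearly to $\C(t)[v]$. By Proposition~\ref{prop:no_poles}, it takes $h\cdot\C[t][v]$
into $\C[t]$.

\begin{lemma}[Estimates]\label{lemma:estimates}
Let $v\in\LL$ be any root of $Q$, and let $x$ be a point of the orbit of $0$. Then $x$ is at
distance less than $|t|$ from one of $0,t\alpha_1,\dots,t\alpha_{d-2}$, and
\begin{enumerate}
\item $|f'(x)|=T|x|$;
\item if $|z-x|<|x|$, then $f'(z)=f'(x)(1+o)$ and $f(z)-f(x)=f'(x)(z-x)(1+o)$;
\item $|xq(x)|\le|t|^{(d-1)/2}$, with equality only if $|x|<|t|$ and $|f(x)-v|=|t|$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|v|>|t|$ the orbit escapes. If $|v|\le|t|$ and $|x|>|t|$ it also escapes. So all its points
have absolute value at most $|t|$, and $|x^2q(x)|=|f(x)-v|\le|t|$. This proves the first
assertion.

In $f'=2xq+x^2q'$, the first term dominates near $0$ and the second near $t\alpha_i$. This gives
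(1). On the disk $|z|\le|x|$ we have $|f-v|\le T|x|^2$. So the $m$th Taylor coefficient of $f$
at $x$ is at most $T|x|^{2-m}$ for $m\geq1$, and (2) follows. For (3), near $t\alpha_i$ we have
$|xq(x)|=|f(x)-v|/|t|\le1$, while near $0$ we have $|xq(x)|^2=T|f(x)-v|$.
\end{proof}

Fix an end. Put $a_j:=(f^j)'(v)$ and $\Delta_j:=|a_j|$. If $j\ge1$ and $\Delta_{j-1}\ne0$, put
$\rho_j:=|x_j|/\Delta_{j-1}$. By Lemma~\ref{lemma:estimates}(1),
\begin{equation}\label{eq:rho}
\Delta_j=T\rho_j\Delta_{j-1}^2\qquad\text{and}\qquad T|x_j|^2=\rho_j\Delta_j .
\end{equation}

\begin{lemma}[Dichotomy]\label{lemma:dichotomy}
Either $\Delta_j>1$ for all $j\ge1$ and $|\lambda|>1$; or there is a first $s\ge1$ with
$\Delta_s\le1$, and then $\rho_j>1/(T\Delta_{s-1}^2)$ for $1\le j<s$.
\end{lemma}
\begin{proof}
Suppose $\Delta_1,\dots,\Delta_i>1$. Let $l\geq 1$ be the first index with
$\rho_l\le\rho_i\Delta_i$; thus $l\le i$. We have $|x_{i+1}-v|\le T|x_i|^2=\rho_i\Delta_i$. By
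Lemma~\ref{lemma:estimates}(2) and induction, for $0<j<l$,
$$|x_{i+j}-x_j|\le\rho_i\Delta_i\Delta_{j-1}<|x_j| .$$
Hence for these $j$,
$$\Delta_{i+j}=\Delta_i\Delta_j>1\qquad\text{and}\qquad\rho_{i+j}=\rho_j/\Delta_i>\rho_i .$$
Moreover, by \eqref{eq:rho},
$$1<\Delta_l=T\rho_l\Delta_{l-1}^2\le T\rho_i\Delta_i\Delta_{l-1}^2
=(\Delta_{i+l-1}/\Delta_{i-1})^2 .$$

Start with $i=1$, and replace $i$ by $i+l$ for as long as $\Delta_i>1$. Along this chain
$\Delta_{i-1}$ strictly increases. If the chain is infinite, then all $\Delta_j>1$ for $j\ge1$.
Since $\Delta_{j+n}=|\lambda|\Delta_j$ for large $j$, we must then have $|\lambda|>1$.
Otherwise the chain stops at $s$. For its earlier terms $i$ we have
$\rho_i=\Delta_i/(T\Delta_{i-1}^2)>1/(T\Delta_{s-1}^2)$, and the indices in between have
$\rho_{i+j}>\rho_i$.
\end{proof}

In the second case $f$ has a quadratic renormalization. We use the classical transversality
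theorem for $G_c(z)=z^2+c$ (see \cite{DH}): the roots $c$ of $G_c^n(0)$ are simple, and so are
those roots of $G_c^{k+n}(0)-G_c^k(0)$ for which $0$ is not periodic.

\begin{proposition}[Derivative]\label{prop:derivative}
At every end, $|\partial_vQ|=T^J|\Pi|$.
\end{proposition}
\begin{proof}
Since $\Delta_J=T^J|\Pi|\ne0$, we must show that
\begin{equation}\label{eq:sum}
\frac{\partial_vQ}{a_J}=\sum_{j=0}^J\frac1{a_j}-\frac{a_{k-1}}{a_J}\sum_{j=0}^{k-1}\frac1{a_j}
\end{equation}
has absolute value $1$. Here the second term is absent if $k=0$, and otherwise
$a_J/a_{k-1}=\lambda$. In the first case of Lemma~\ref{lemma:dichotomy}, the right side is $1+o$.

In the second case put $\kappa:=q(0)a_{s-1}$, $B:=\{|\kappa z|\le1\}$ and
$r:=1/(T\Delta_{s-1}^2)$. For $z\in B$ we have $f(z)-v=q(0)z^2(1+o)$, of absolute value at most
$r$. As $r<\rho_j$ for $0<j<s$, Lemma~\ref{lemma:estimates}(2) gives
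$$|f^j(z)-x_j|<|x_j|,\qquad (f^j)'(f(z))=a_j(1+o)\qquad(0<j<s),$$
and $f^s(z)=x_s+\kappa z^2(1+o)$. Also $|\kappa x_s|=\Delta_s\le1$. So $f^s$ maps $B$ into
itself. In the coordinate $\xi=\kappa z$ it is a polynomial $F$ with integral coefficients, whose
reduction is some $G_c$. Put $\xi_i:=\kappa x_{is}$. Then
$$a_{is}=(1+o)\prod_{m=1}^i2\xi_m,\qquad |a_{is+j}|=|a_{is}|\,\Delta_j\quad(0<j<s).$$

For $0<j<s$ we have $T|x_{is+j}|^2=\rho_j\Delta_j>r$, so $x_{is+j}\notin B$. Hence $s\mid n$.
If $k\ge1$ then $s\mid k-1$ too. For otherwise $|x_J-x_{k-1}|<|x_{k-1}|$, and
Lemma~\ref{lemma:estimates}(2) would give $f(x_J)\ne f(x_{k-1})$.

Suppose $0$ is periodic for $G_c$, of period $m$. Then $F^m(\xi)=\xi_m+\xi^2u(\xi)$ with $u$
integral, $|u(0)|=1$ and $|\xi_m|<1$. If $\xi_m\ne0$, then $F^m$ maps the disk
$|\xi-\xi_m|<|\xi_m|$ into itself, multiplies distances there by $|\xi_m|$, and does not fix
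$\xi_m$. The orbit would be infinite. So $\xi_m=0$, which means $k=0$ and $n=ms$. If instead
$0$ is not periodic for $G_c$, then $k\ge1$ and $|\xi_i|=1$ for all $i\geq 1$.

In both cases, for $0\le j\le J$, we have $|a_j|=1$ if $s\mid j$ and $|a_j|>1$ otherwise. So
\eqref{eq:sum} reduces to the same expression for the family $G_c$, with $(k,n)$ replaced by
$(0,m)$ or by $(1+(k-1)/s,\,n/s)$ respectively. This is nonzero by transversality.
\end{proof}

\begin{corollary}[Vanishing]\label{cor:vanishing}
Let $g\in h\cdot\C[t][v]$. If $|g|\le T^J$ at every end, then $\tau_C(g)$ is constant. If
$|g|<T^J$ at every end, then $\tau_C(g)=0$.
\end{corollary}
\begin{proof}
$\tau_C(g)$ is a polynomial in $t$, of absolute value at most $T^{-J}\max|g|$.
\end{proof}

\section{Words}\label{section:words}

\subsection{Blocks}

Define monic polynomials $\beta_i$ of degree $i$ by
$$\beta_i(x):=x^i\quad(0\le i\le d-2),\qquad\beta_{d-1}(x):=xq(x),\qquad\beta_d(x):=x^2q(x).$$

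\begin{definition}[Block]
At an unmarked position $j$, the {\em block of size $i$} is $\beta_i(x_j)$, for $0\le i\le d-1$.
At a marked position it is $\beta_i(x_j)-\beta_i(x_{j'})$, for $1\le i\le d$. A {\em word} is a
choice of size at each position, and its {\em product} is the product of the $J$ blocks. Let
$g_0$ be the product of the word in which every size is $d-2$.
\end{definition}

Each product is divisible by $h$. When $d=3$ we allow one extra freedom: at an unmarked position
the block of size $1$ may be taken to be $x_j-t$ instead of $x_j$. This choice may depend on the
word.

\begin{lemma}[Spanning]\label{lemma:spanning}
The products of the $d^J$ words span $h\cdot\C(t)[v]$ modulo $Q$.
\end{lemma}
\begin{proof}
Order the variables $x_1,\dots,x_J$ so that each marked variable comes ahead of its partner.
This is possible because passing to partners never leads to a cycle. Order monomials by total
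degree and then lexicographically. The quotient of a product by $h$ has leading monomial
$\prod x_j^{\epsilon_j}$, where $\epsilon_j$ is the size at an unmarked position, and the size
minus one at a marked position. So every monomial with all $\epsilon_j<d$ occurs as a leading
monomial. Modulo $Q$ we have $x_j^2q(x_j)=x_{j+1}-x_1$ with $x_{J+1}=x_k$, and this expresses
$x_j^d$ by monomials of lower degree. The lemma follows by induction on the order.
\end{proof}

By Lemma~\ref{lemma:estimates}, at every end a block of size $i$ has absolute value at most
\begin{equation}\label{eq:blocks}
|t|^i\quad(i\le d-2),\qquad|t|^{(d-1)/2}\quad(i=d-1),\qquad|t|\quad(i=d).
\end{equation}

\begin{lemma}[Higher degree]\label{lemma:higher}
If $d\ge4$, then $\tau_C(g)=0$ for the product $g$ of every word other than that of $g_0$.
\end{lemma}
\begin{proof}
The bounds \eqref{eq:blocks} are at most $T$, with equality only for $i=d-2$. Apply
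Corollary~\ref{cor:vanishing}.
\end{proof}

\begin{remark}
When $k=0$, the degree of $g_0$ in $v$ is $(d-2)(d^J-1)/(d-1)$. This is the number of leaves of
depth at most $J$ in the tautological lamination \cite{Calegari}. The reason is that $g_0$ has
the degree of $\prod_jf'(x_j)/x_j$. The roots of the latter are the parameters at which the
marked orbit runs into another critical point, and these collisions are what the leaves record.\end{remark}

\subsection{Degree 3}

For cubics $T=|t|$, and every block of positive size can reach this bound. So we must look more
closely.

\begin{example}[Period 3]
Let $(k,n)=(0,3)$. The component $v=0$ of $\{x_3=0\}$ contributes nothing to the sum of
residues, so $\tau_D(g)$ is the coefficient of $v^8$ in the remainder of $gx_1x_2$ modulo $x_3$.
For $g_0=x_1x_2$ this is $1$. For the word $21$ take $g=x_1(x_1-t)(x_2-t)$. Then
$gx_1x_2=x_3-v-vx_2(x_2-t)$, so $\tau_D(g)=0$. The next lemma shows that this vanishing holds on
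each component separately.
\end{example}

The moduli space of cubics is the quotient by the symmetry $(t,v)\mapsto(-t,-v)$, which changes
the sign of every $x_j$. Call $C$ {\em symmetric} if it is invariant.

At an end, put $w_j=0$ if $|x_j|<|t|$, and $w_j=1$ if $|x_j-t|<|t|$. Note that $w_0=0$ and
$w_{J+1}=w_k$; we identify the position $J+1$ with $k$. Consider the condition
$$(A_j):\qquad w_j=0\ \text{ and }\ w_{j+1}\ne w_1 .$$
By Lemma~\ref{lemma:estimates}(3), a block at position $j$ has absolute value $|t|$ only if it
meets the following {\em requirement}:
$$\begin{array}{lll}
\text{unmarked,}&\text{size 1:}& w_j=1\text{ for the block }x_j,\quad w_j=0\text{ for the block }x_j-t;\\
\text{unmarked,}&\text{size 2:}& (A_j);\\
\text{marked,}&\text{size 1:}& w_j\ne w_{j'};\\
\text{marked,}&\text{size 2:}& (A_j)\text{ or }(A_{j'});\\
\text{marked,}&\text{size 3:}& w_{j+1}\ne w_{j'+1}.
\end{array}$$
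Thus we can {\em prescribe} the letter $w_j$ at each unmarked position of size $1$. The
{\em zero prescription} makes all these letters $0$. The {\em prescription at $u$} makes $w_u=1$
and the others $0$.

If some size is $0$, or if the requirements are inconsistent, then $\tau_C(g)=0$ by
Corollary~\ref{cor:vanishing}. In particular $\tau_C(g_0)$ does not depend on the prescription,
since changing one letter adds $\pm t$ times a product with a block of size $0$.

\begin{lemma}[Cubic words]\label{lemma:cubic}
Let $d=3$ and $(k,n)\ne(1,2),(2,2)$. For each word there are a prescription and a constant $c$
such that the product $g$ satisfies $\tau_C(g)=c\,\tau_C(g_0)$ for every symmetric $C$.
\end{lemma}
\begin{proof}
We may assume that all sizes are positive and not all equal to $1$. If $k=0$, some size is $2$.
The zero prescription then forces all letters to be $0$, so no $(A_j)$ holds, and $c=0$. From
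now on $k\ge1$.

Under the symmetry, blocks of size $2$ are even and the other blocks are odd. Also $\Pi$ is
multiplied by $(-1)^J$, and $\partial_vQ$ is even. So if the number of blocks of size $2$ is odd,
then $\tau_C(g)$ is an odd function of $t$. It is constant, so it vanishes. We may therefore
assume that {\em the number of blocks of size $2$ is even}.

{\em The case $n\ge3$.} We show that the requirements can be made inconsistent. By
Definition~\ref{definition:marking} and \eqref{eq:partners}, the position $1$ is unmarked, and
so is $j'+1$ for every marked $j$.

Try the zero prescription. All unmarked letters are then $0$, so no $(A_{j'})$ holds. A block of
size at least $2$ at position $j$ requires $w_{j+1}=1$, and a block of size $2$ requires $w_j=0$
as well. So we are done unless
\begin{center}
$(*)$\quad every block of size at least $2$ is followed by a marked block of size $1$ or $3$.
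\end{center}
Assume $(*)$. Since $J+1=k$ is unmarked, the block at $J$ has size $1$.

Suppose that $\omega\ge2$, and that a block of size at least $2$ at $j$ is followed by a block of
size $1$ at $j+1<J$. Put $u:=(j+1)'$. Since $n\ge6$, \eqref{eq:partners} shows that $u\ge2$ and
that $u$ and $u+1$ are unmarked. So $u$ has size $1$ by $(*)$. If $j$ is marked then $j'+1\ne u$,
because $j-j'$ and $j+1-u$ are the numbers $n/p$ for two different primes. The prescription at
$u$ therefore forces $w_{j+1}=w_1=0$, and also $w_{j'+1}=0$ if $j$ is marked. The requirement at
$j$ fails.

So if $\omega\ge2$, we may assume that the blocks of size at least $2$ form a single run ending
at $J-1$. If $\omega=1$, then $(*)$ confines these blocks to $J-2$ and $J-1$. Either way, by
$(*)$ at most one of them has size $2$, and by parity none does. Hence all unmarked blocks have
size $1$, and the block at $J-1$ has size $3$. Let $u:=(J-1)'+1$, an unmarked position with
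$u\ge k$. The blocks at $J-1$ and $J$ require $w_J\ne w_u$ and $w_J\ne w_{k-1}$. This is
impossible with the prescription at $u$.

{\em The case $n\le2$.} Blocks of size $3$ can be ignored. The one at $J$ vanishes at every end,
and for $n=2$ the one at $k$ equals minus the block of size $1$ there. The zero prescription
disposes of a block of size $2$ at a position $j\le k-2$. What remains are the words whose only
sizes different from $1$ are at $k-1,\dots,J$, where they read $22$ if $n=1$, and $221$, $122$ or
$212$ if $n=2$. In the latter case $k\ge3$.

For $221$ the zero prescription forces $w_k=w_{k+1}=1$, so the requirement at $k$ fails. For the
other three words, the requirements force a unique sequence of letters:
$$\begin{array}{cccc}
\text{sizes}&\text{prescription}&w_{k-1}\cdots w_J&\text{condition used}\\ \hline
22&\text{zero}&01&(A_{k-1})\\
122&\text{at }k-1&110&(A_{k+1})\\
212&\text{at }1&001&(A_{k-1})
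\end{array}$$
At an end with these letters, both blocks of size $2$ are $\pm x_jq(x_j)(1+o)$, where $(A_j)$ is
the condition listed. Now $(x_jq(x_j))^2=q(x_j)(x_{j+1}-v)=\pm t^2(1+o)$. So $g=\pm t^J(1+o)$,
with a sign determined by the letters, and $|g|<|t|^J$ at all other ends. The same holds for
$g_0$, with the prescription that matches these letters. So $|g-cg_0|<|t|^J$ at every end, for
$c=1$ or $c=-1$.
\end{proof}

\begin{theorem}[Polynomials]\label{thm:polynomial}
$\SS^d_{k,n}$ is irreducible for all $d\ge3$, $k\ge0$ and $n\ge1$. If $d\ge4$, then $D$ itself is
irreducible.
\end{theorem}
\begin{proof}
Leave aside for a moment the two cubic types excluded from Lemma~\ref{lemma:cubic}. Suppose $C$
and $C'$ are distinct components of $D$ if $d\ge4$, or distinct orbits of components under the
symmetry if $d=3$. By Lemmas~\ref{lemma:spanning}, \ref{lemma:higher} and \ref{lemma:cubic}, the
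functionals $\tau_C$ and $\tau_{C'}$ on $h\cdot\C(t)[v]$ are linearly dependent. But the
functionals $b\mapsto\tau_C(hb)$ and $b\mapsto\tau_{C'}(hb)$ are combinations, with nonzero
coefficients, of evaluations at two disjoint nonempty sets of ends. Evaluations of polynomials at
distinct points are independent over $\LL$. This is a contradiction.

For cubics of type $(1,2)$ the equation is $x_2-t=(v-t)(v^2+1)=0$ with $v\ne t$. This gives two
lines, exchanged by the symmetry.

For cubics of type $(2,2)$ put $r:=x_3$. From $f(r)=f(v)=x_2$ we get $r+v\ne0$ and
$$t=\frac{r^2+rv+v^2}{r+v},\qquad x_2=v-\frac{r^2v^2}{r+v}.$$
So $a:=rv$ and $b:=v^2$ determine $f$ up to the symmetry. The remaining equation $f(x_2)=r$ gives
$(x_2-v)(x_2+v+r-t)=-1$, which becomes
$$(a^2-1)b^2-(a^4-2a^3+2a)b-a^2=0 .$$
The coefficients of this quadratic in $b$ are coprime. Its discriminant is
$a^4\bigl((a^2-2a)^2+4(a-1)\bigr)$, which is not a square. So this curve is irreducible.
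\end{proof}

\begin{remark}
Corollary~\ref{cor:vanishing} is a relation of Euler--Jacobi type. The idea of proving
irreducibility by comparing the growth at infinity of monomials in the points of an orbit goes
back to Bousch's work on the dynatomic curves of $z^2+c$ \cite{Bousch}.
\end{remark}

\section{Rational maps}\label{section:rational}

We pass from polynomials to rational maps by specialization. Ramadas \cite{Ramadas} used this
idea in degree $2$, to deduce the irreducibility of $\RR^2_{0,n}$ from the conjectured
irreducibility over $\mathbb Q$ of the Gleason polynomials.

\begin{lemma}[No landing]\label{lemma:no_landing}
Let $F(z)=b+z^mu(z)$ with $m\ge2$, where $u$ ranges over a compact family of holomorphic
functions on a disk about $0$, with $u(0)\ne0$. If $b\ne0$ is small enough, the orbit of $0$ is
infinite.
\end{lemma}
\begin{proof}
Fix a small $\epsilon>0$. For small $b$, the derivative of $F$ on the disk $|z-b|<\epsilon|b|$ is
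$mu(0)b^{m-1}$ up to a small relative error. So $F$ is an injective contraction of this disk into
itself, and it does not fix $b$.
\end{proof}

\begin{theorem}[Rational maps]\label{thm:rational}
$\RR^d_{k,n}$ is irreducible for all $d\ge3$, $k\ge0$ and $n\ge1$.
\end{theorem}
\begin{proof}
Consider the family
$$f(z)=v+\frac{z^2q(z)}{\sigma(z)},\qquad\deg\sigma\le d-1,\quad\sigma(0)=1,$$
with $q$ monic of degree $d-2$. Let $Z$ be the set of parameters for which $f$ has degree $d$ and
$0$ has type $(k,n)$, with an orbit that avoids $\infty$. A rational map with a marked critical
point can be put in this form as soon as it has a fixed point off the marked orbit. If it has
none, it has only one fixed point, and this is a condition of codimension greater than $1$. So
the image of $Z$ is dense in $\RR^d_{k,n}$.

Homogenize $q$ and $\sigma$ in degrees $d-2$ and $d-1$. Then $x_j=A_j/B_j$, where $A_0=0$,
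$B_0=1$ and
$$B_{j+1}=B_j\,\sigma(A_j,B_j),\qquad A_{j+1}=vB_{j+1}+A_j^2\,q(A_j,B_j).$$
By induction, $\deg_vA_j\le d^{j-1}$ and $\deg_vB_j<d^{j-1}$ for $j\ge1$. So the polynomial
$$\widetilde Q:=A_{k+n}-A_kB_{k+n}/B_k$$
has degree at most $d^J$ in $v$. Its restriction to $\sigma=1$ is $Q$, which has degree exactly
$d^J$. Hence each factor of $\widetilde Q$ keeps its degree in $v$ under this restriction.

The set $Z$ is open in $\{\widetilde Q=0\}$. Let $P$ be an irreducible factor of $\widetilde Q$
whose zero set meets $Z$. It involves $v$, because Lemma~\ref{lemma:no_landing} shows that for
fixed $(q,\sigma)$ the critical orbit is infinite for small $v\ne0$. So $P|_{\sigma=1}$ is a
nonconstant factor of $Q$. Its zeros are limits of points of $Z$.

We claim that they lie in $D$. Let $f_0$ be a generic point of a component of $\{Q=0\}$. By
Lemma~\ref{lemma:estimates}(1), the critical point $0$ of $f_0$ is simple and its orbit contains
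no other critical point. Also, the multiplier of its cycle is not a root of unity. For otherwise
$\lambda$ would be a constant of modulus $1$ on the component. But the component contains a
postcritically finite map $z^d+v$, which has no indifferent cycle. Now suppose $f_0$ is a limit
of points of $Z$, but does not have type $(k,n)$. By Lemma~\ref{lemma:collisions}, $k\ge1$ and
$0$ is periodic of period $n$ for $f_0$. Apply Lemma~\ref{lemma:no_landing} to $f^n$: for all $f$
near $f_0$, the orbit of $0$ is periodic or infinite. This is a contradiction, and the claim
follows.

So every component of the closure of $Z$ contains a component of $D$. Two of them cannot contain
the same one, because the components of $D$ are simple factors of $Q$. Each component of $D$ lies
in one of them, because $Z$ is open in $\{\widetilde Q=0\}$. By Theorem~\ref{thm:polynomial}, the
components of $D$ are permuted transitively by conjugation by $(d-1)$st roots of unity. The same
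therefore holds for the components of the closure of $Z$, and they all have the same image in
moduli space.
\end{proof}

For quadratic rational maps the polynomial locus meets $\RR^2_{k,n}$ in a finite set, and
Theorem~\ref{thm:polynomial} has no analog. Traces can still be defined over the multiplier of a
fixed point, but they may acquire poles at roots of unity.

\begin{question}
Can these poles be controlled well enough to prove that $\RR^2_{k,n}$ is irreducible by the same
method?
\end{question}

\end{document}
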